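# Irreducibility at every prime for Hilbert–Siegel modular forms and self-dual representations of odd rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Galois representations attached to a cohomological genus two Hilbert–Siegel cusp form of general type are irreducible at every prime, over any totally real field and at any level. We prove the same for regular algebraic, essentially self-dual, cuspidal representations of $\mathrm{GL}_n$ over totally real fields when $n$ is odd and prime to $7$, and for all odd $n$ under a mild condition on the weight. No hypothesis is made on the residual representation.

## 1. Introduction

Let $F^+$ be a totally real field, and let $\pi$ be a regular algebraic, essentially self-dual, cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_{F^+})$. To each prime $p$ and each isomorphism $\iota:\overline{\mathbb Q}_p\to\mathbb C$ there is attached a semisimple Galois representation $r_\iota(\pi)$ [BLGGT, Theorem 2.1.1]. It is conjectured to be irreducible.

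Dieulefait [Di] considered semistable genus two Siegel cusp forms over $\mathbb Q$ of weight $k>3$ and multiplicity one. He proved that reducibility at one odd prime not dividing the level forces the form to be endoscopic or of Saito–Kurokawa type.

### Previous results

* **Genus two over $\mathbb Q$.** Ramakrishnan's argument [Ra] reduces the problem to the Fontaine–Mazur conjecture for $\mathrm{GL}_2/\mathbb Q$. With Pan's theorem it gives all $p\ge5$ [We]. The required case of that conjecture is now known for $p\ge3$ (see [Th]), and a proof for $p=2$ has been announced (see the account in arXiv:2610.17090). Over general totally real fields it is open. Thorne [Th] treats the potentially crystalline ordinary case of weights $\{0,1\}$.
* **Every prime, over totally real fields.** Irreducibility is known for $n\le3$ (Ribet, Taylor, Blasius–Rogawski, Böckle–Hui [BH]). It is also known for representations of $\mathrm{GL}_4$ that are not essentially self-dual [Sh].
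* **Almost all primes.** Hui [Hu] proved irreducibility for all but finitely many $p$ when $n\le6$, following Calegari–Gee and Xia.
* **General $n$.** Patrikis–Taylor [PT] obtained a positive density of primes. For odd $n$, Feng–Whitmore [FW] obtained density one when $7\nmid n$, and Dai [Da] removed that restriction. Hui–Lee [HL] treat monodromy of type $A_1$.

### New results

If $n=2g+1$, the infinitesimal character of $\pi$ at a real place $\tau$ is a translate of $\{0,\pm a_{\tau,1},\dots,\pm a_{\tau,g}\}$, with $a_{\tau,1}>\dots>a_{\tau,g}>0$. The *monodromy group* of a representation is the Zariski closure of its image.

**Theorem A.** *Let $\pi$ be as above, with $n$ odd. Assume that $7\nmid n$, or that for some $\tau$ no $a_{\tau,i}$ is the sum of two distinct others. Then for every $p$ and $\iota$, the representation $r_\iota(\pi)$ is irreducible on every open subgroup. The identity component of its monodromy group is independent of $(p,\iota)$.*

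**Theorem B.** *Let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_4(\mathbb A_{F^+})$ of symplectic type. Then $r_\iota(\Pi)$ is irreducible for every $p$ and $\iota$.*

Theorem B extends Dieulefait's uniformity principle to every totally real field, level, cohomological weight and prime. One member of the family is reducible if and only if all are, and this happens exactly when the transfer to $\mathrm{GL}_4$ is not cuspidal. For the existence of the transfer see [We] and [GT]. Theorems A and B themselves do not use Arthur's classification.

Theorem A gives the same principle for standard Galois representations in higher genus. For example, it applies to a Siegel eigenform of genus $g$ and scalar weight $k\ge\max(g+1,2g-1)$ whose standard lift is cuspidal.

We do not treat monodromy with a factor $G_2$, even $n>4$, or non-cohomological weights.

### Method

We do not lift automorphy for the constituents of a hypothetical decomposition $\rho=\bigoplus\sigma_i$. We use the cohomology of a unitary Shimura variety to deform $\rho$ with prescribed ramification at Taylor–Wiles primes (§5). Global reciprocity forces this deformation to remain a direct sum (§6). It follows that many twists $\bigoplus\sigma_i\otimes\psi^i$ are automorphic (§§7–8). A linear relation among these twists contradicts cuspidality.

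Several ideas are borrowed. Taylor–Wiles primes without residual hypotheses come from Pan and Newton–Thorne [NT]. Patching by ultrafilters is due to Scholze, and the language of ultraprimes to Sweeting. The tensor factorisation in §2 follows [FW]. The use of Fitting ideals in §8 goes back to Wiles and Lenstra.

## 2. Reduction to one case

Let $n$ be odd. After twisting, $\pi$ is self-dual with trivial central character. Normalise $r_\iota(\pi)$ so that its Frobenius eigenvalues are the Satake parameters. It is then pure of weight $0$, has Hodge–Tate weights $\{0,\pm a_{\tau,i}\}$, and takes values in $\mathrm{SO}_n$ [BLGGT, Theorem 2.1.1]. Write $\mathbf M_\iota$ for its monodromy group.

**Theorem C.** *The group $\mathbf M_\iota$ is never $\prod_{i=1}^m\mathrm{SO}(V_i)$ for an orthogonal decomposition into $m\ge2$ nonzero spaces, of which exactly one has odd dimension and none has dimension $2$.*

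We deduce Theorems A and B from this. By Serre, the rank of $\mathbf M_\iota$ and the field $F^{\rm conn}$ cut out by $\pi_0(\mathbf M_\iota)$ are independent of $(p,\iota)$; see [Da, §2.1].

**Lemma 2.1.** *If one $\mathbf M_\iota$ is $\mathrm{SO}_n$, or is $\mathrm{Sym}^{n-1}\mathrm{SL}_2$, then so is every $\mathbf M_\iota$.*

*Proof.* Every $\mathbf M_\iota$ is connected. A character of it gives a de Rham character of weight zero of a totally real field, which has finite order. So $\mathbf M_\iota$ is semisimple.

The connected semisimple subgroups of maximal rank in $\mathrm{SO}_n$ are $\mathrm{SO}_n$ and the groups in Theorem C. This settles the first case.

In the second case, $\mathbf M_\iota$ is the image of a multiplicity-free orthogonal representation of $\mathrm{SL}_2$. Each constituent has odd dimension, so contains the Hodge–Tate weight $0$. Hence there is only one constituent. ∎

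*Proof of Theorem A.* By [PT, Theorem D] and [BLGGT, Proposition 5.3.2], we can choose a large prime $\ell$ and $\iota_0$ with two properties. First, $\rho_0=r_{\iota_0}(\pi)$ is irreducible. Second, each constituent of $\rho_0$ over $F^{\rm conn}$ is residually irreducible over $F^{\rm conn}(\zeta_\ell)$.

Put $\mathbf M=\mathbf M_{\iota_0}$. Regularity makes the restriction to $\mathbf M^\circ$ multiplicity-free. Its summands are permuted transitively by $\mathbf M$, so their number is odd and one is self-dual. They are then all self-dual of odd dimension, and all contain the Hodge–Tate weight $0$. Thus $\mathbf M^\circ$ acts irreducibly, and its centre is trivial.

Write $\mathbf M^\circ=\prod\mathbf M_k$ with simple factors, acting on $\bigotimes W_k$. Each $W_k$ is self-dual, odd-dimensional and weight-multiplicity-free. By Howe's classification [Ho, §4.6], it is one of:

* the standard representation of an odd orthogonal group;
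* an even symmetric power of $\mathrm{SL}_2$;
* the $7$-dimensional representation of $G_2$.

The last has weights $0,\pm x,\pm y,\pm(x+y)$, so our hypothesis excludes it.

These groups have no outer automorphisms, so $\pi_0(\mathbf M)$ permutes the factors faithfully. An involution that exchanges $\mathbf M_k$ with another factor has trace divisible by $\dim W_k$. Complex conjugations have trace $\pm1$, since $n$ is odd and $\rho_0$ is irreducible [Ta]. Hence $F^{\rm conn}$ is totally real.

Over $F^{\rm conn}$ we have $\rho_0=\bigotimes\rho_k$. Each $\rho_k$ is orthogonal, regular, Fontaine–Laffaille, and residually irreducible over $F^{\rm conn}(\zeta_\ell)$. By [BLGGT, Theorem C], it becomes some $r_{\iota_0}(\pi_k)$ over a totally real extension. By Lemma 2.1, $r_\iota(\pi_k)$ has monodromy group $\mathbf M_k$ for every $\iota$.

Over a common extension, $r_\iota(\pi)\cong\bigotimes r_\iota(\pi_k)$. So $\mathbf M_\iota^\circ$ is a subgroup of $\prod\mathbf M_k$ of full rank that surjects onto each factor. By Goursat's lemma it is the whole product. ∎

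*Proof of Theorem B.* Symplectic type means that $L^S(s,\Pi,\wedge^2\otimes\eta^{-1})$ has a pole at $s=1$ for some $\eta$. This pole is simple, $\Pi\cong\Pi^\vee\otimes\eta$, and $\Pi$ has central character $\eta^2$. By Kim [Ki],
$$\wedge^2\Pi\otimes\eta^{-1}=1\boxplus\Pi_5,$$
where $\Pi_5$ is a self-dual isobaric sum of nontrivial unitary cuspidal representations.

At a real place, the infinitesimal character of $\Pi$ is a translate of $\{\pm a,\pm b\}$ with $a>b>0$. That of $\Pi_5$ consists of the distinct integers $0,\pm(a+b),\pm(a-b)$. By Clozel's purity lemma, each cuspidal constituent of $\Pi_5$ has a symmetric subset of these exponents. It is therefore self-dual and has a Galois representation. Exactly one constituent $\Pi'$ has odd degree, and only this one has the exponent $0$. By Theorem A, $r_\iota(\Pi')$ is irreducible.

Suppose $r_\iota(\Pi)$ is reducible. The determinant of a subrepresentation is a pure de Rham character of a totally real field, so the centred Hodge–Tate weights of the subrepresentation sum to zero. Hence $r_\iota(\Pi)=\tau_1\oplus\tau_2$ with $\dim\tau_i=2$.

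Write $\eta$ also for the corresponding Galois multiplier. The characters $\delta_i=\eta^{-1}\det\tau_i$ have Hodge–Tate weight $0$, and $\delta_1\oplus\delta_2$ embeds in $\wedge^2r_\iota(\Pi)\otimes\eta^{-1}$. Thus $\delta_1\oplus\delta_2=1\oplus r_\iota(\Pi')$. Since $\delta_1\delta_2=1$, we get $\Pi'=1$, a contradiction. ∎

## 3. Setup for Theorem C

Suppose from now on that $\rho=r_\iota(\pi)=\bigoplus_{i=1}^m\sigma_i$ contradicts Theorem C, and put $n_i=\dim\sigma_i$. The $\sigma_i\otimes\sigma_j$ with $i<j$ are irreducible and pairwise non-isomorphic on every open subgroup. At most one $n_i$ equals $1$.

We work over a finite extension $E/\mathbb Q_p$ with integers $\mathcal O$, enlarged when necessary. Absolute Galois groups are written $\Gamma_F$ and $\Gamma_v$, and $\chi_p$ is the cyclotomic character.

### Base change

Choose $K_i=\mathbb Q(\sqrt{-\ell_i})$ for $i\in\mathbb Z/3$, with large primes $\ell_i\equiv3\pmod4$, such that $\ell_i$ splits in $K_{i+1}$. Require also that $p$, and all rational primes above which $F^+$ or $\pi$ ramifies, split in $K_1$. Put $F=F^+K_1K_2K_3$, and replace $F^+$ by the maximal totally real subfield of $F$.

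The monodromy group is connected, so it is unchanged. For the same reason $\rho$ has no self-twists over any finite extension, so the base change $\pi_F$ is cuspidal [AC].

Now $[F^+:\mathbb Q]$ is even and $F/F^+$ is unramified at all finite places. Let $S$ be a finite set of places of $F^+$, all split in $F$, containing the places above $p$ and above every rational prime where $F$ or $\pi$ ramifies. Fix a complex conjugation $c$.

### The adjoint representation

Use an orthonormal basis adapted to the $\sigma_i$, and let $\mathrm{Gal}(F/F^+)$ act on $\mathrm{GL}_n$ by inverse transpose. Then
$$\tilde\rho(\gamma)=\rho(\gamma)\rtimes\gamma|_F$$
is a homomorphism on $\Gamma_{F^+}$. Its adjoint representation is
$$\mathfrak g=\mathfrak{gl}_n=\mathfrak d\oplus\mathfrak o,\qquad \mathfrak d=\bigoplus_i\mathrm{End}(\sigma_i),\qquad \mathfrak o=\bigoplus_{i<j}\mathfrak g_{ij},$$
where $\mathfrak g_{ij}=\mathrm{Hom}(\sigma_j,\sigma_i)\oplus\mathrm{Hom}(\sigma_i,\sigma_j)$. Let $1_i\in\mathfrak d$ be the identity of $\sigma_i$. For $M=\mathrm{End}(\sigma_i)$, $\mathfrak g_{ij}$ or $E1_i$, we have $H^0(M)=H^0(M^*(1))=0$ and
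$$\sum_{v|p}\dim D_{\rm dR}(M|_{\Gamma_v})/\mathrm{Fil}^0=\sum_{v|\infty}\dim H^0(\Gamma_v,M).\tag{3.1}$$
Indeed, both sides are $[F^+:\mathbb Q]$ times $n_i(n_i-1)/2$, $n_in_j$ or $0$, respectively.

The Weil–Deligne representations of $\rho$ are pure at all finite places [Ca]. Thus $\mathrm{Hom}_{\Gamma_v}(\mathfrak g,\mathfrak g(1))=0$. Also, if $M$ is a successive extension of direct summands of $\mathfrak g|_{\Gamma_v}$, de Rham when $v|p$, then
$$H^1_f(\Gamma_v,M)=H^1_g(\Gamma_v,M).\tag{3.2}$$
For $v\nmid p$, the right side means all of $H^1$.

### Unitary groups

Let $G_0$ be a totally definite unitary group in $n$ variables for $F/F^+$. Let $G$ be one of signature $(1,n-1)$ at one real place and definite at the others. Since $n$ is odd, both are quasi-split at every finite place, and we identify their finite adelic points.

Let $\xi$ be the algebraic representation given by the weight of $\pi_F$, and $\mathcal A(G_0)$ the space of algebraic modular forms of weight $\xi$. The Shimura varieties $X$ of $G$ are projective of dimension $n-1$ over $F$. Let $\mathcal L$ be the local system attached to $\xi$, Tate twisted by $(n-1)/2$. Then $H^i(X_{\bar F},\mathcal L)$ is pure of weight $i-(n-1)$.

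We use the following known results.

**(U1)** An automorphic representation $x$ of a definite unitary group has an isobaric base change, compatible at split and unramified places [La, Corollaire 5.3]. If $x\subset\mathcal A(G_0)$, it has a semisimple Galois representation $r_x$ with $r_x^c\cong r_x^\vee$. This representation is unramified where $x$ is, is de Rham with the Hodge–Tate weights of $\rho$, and satisfies local–global compatibility up to semisimplification at split places. See [Gu], [BLGGT, Theorem 2.1.1] and [Ca].

**(U2)** The representation $\pi_F$ descends to a representation $\pi_f$ of $G_0(\mathbb A^\infty)$, unramified outside $S$, which has multiplicity one in $\mathcal A(G_0)$ [La, Théorèmes 5.4 and 5.9].

Now let $H$ be a product of at least two definite unitary groups, of total rank $n$ and quasi-split at all finite places. Choose the characters defining the endoscopic $L$-embeddings to be unramified outside $S$, adding split places to $S$ if needed. From a space of algebraic modular forms on $H$, form a module $\mathcal A_H$ by parabolic induction at split places and Satake transfer at inert places, twisted by these characters. It is a module for the functions on $G(\mathbb A^\infty)$ that are spherical at inert places. By (U1) and Jacquet–Shalika [JS], $\pi_f$ is not a subquotient of $\mathcal A_H$.

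For a prime $w$ of $F$ split over $F^+$, let $T_w$ be the Hecke operator giving the sum of the Satake parameters.

**Proposition 3.1.** *There are finitely many modules $\mathcal A_H$, each with a chosen factor of $H$ and a constant $c_H$, such that*
$$\sum_i(-1)^i\operatorname{tr}\bigl(\mathrm{Frob}_w\, f\mid H^i(X_{\bar F},\mathcal L)\bigr)=\operatorname{tr}(T_wf\mid\mathcal A(G_0))+\sum_Hc_H\operatorname{tr}(T_{w,H}f\mid\mathcal A_H).\tag{3.3}$$
*Here $T_{w,H}$ gives the sum of the Satake parameters from the chosen factor, and $f$ is any test function spherical at inert places. The prime $w$ has degree one, its residue characteristic $\ell$ lies under no place of $S$, and $f$ is the unit at $\ell$.*

*Proof.* We use the stabilised Lefschetz formula [KSZ, Theorem 1], with the test functions of [Ko2, §7]. For large $j$, it expresses the left side, with $\mathrm{Frob}_w^j$ in place of $\mathrm{Frob}_w$, as a sum of stable elliptic distributions on the endoscopic groups $U(a)\times U(n-a)$. The test functions are as follows.

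* Away from $\ell$ and $\infty$, they are transfers of $f$. These are twisted constant terms at split places, and are given by the fundamental lemma at inert places.
* At infinity, they are fixed linear combinations of stable Euler–Poincaré functions.
* At $\ell$, their Satake transforms are fixed linear combinations of the $j$th power sums of the Satake parameters of the two factors at $w$.

We choose between the two conjugate Shimura data so that these power sums occur, rather than those of the inverses. The principal term has coefficient one, and involves the full power sum and the averaged Euler–Poincaré function of $\xi$.

Now stabilise the trace formula of each product of definite unitary groups [Ko1], [La]. Its trace is the stable elliptic distribution of its quasi-split form, plus terms of the same kind for products with more factors. By descending induction on the number of factors, each stable distribution above is a linear combination of traces on definite groups.

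This gives the identity for $j$th powers with $j$ large. Both sides are finite linear combinations of $j$th powers of nonzero numbers, so it also holds for $j=1$. ∎

Fix a level $U$ that is hyperspecial outside $S$, is a deep principal congruence subgroup at $S$, and has $\pi_f^U\ne0$. Consider the finite-dimensional spaces of level $U$ in (3.3). Choose a Hecke operator $t_0$ acting on all of them as an idempotent, of rank one on $\pi_f^U$ and zero on every other simple subquotient.

Its image has dimension one on $\mathcal A(G_0)$ and zero on each $\mathcal A_H$. By (3.3) and purity,
$$V=t_0H^*(X_{U,\bar F},\mathcal L)\ \text{ lies in degree } n-1,\qquad V^{\rm ss}\cong\rho|_{\Gamma_F}.\tag{3.4}$$

## 4. Limits of Taylor–Wiles primes

Fix a nonprincipal ultrafilter on the positive integers $N$. Limits, and the phrase "almost all $N$", refer to it.

An *ultraprime* is a sequence $q=(q_N)$ of degree one primes of $F$ outside $S$, each with a chosen extension to $\bar F$, whose norms tend to $1$ in $\mathbb Z_p$. Let $Q$ be a finite set of ultraprimes, with distinct residue characteristics for each $N$.

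Let $L$ be the extension of $F(\mu_{2p})$ cut out by $\bar\rho^{\rm ss}$. Let $\mathcal G_{Q,N}$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $L$ unramified outside $S$ and the places of $F^+$ below $Q_N$. By class field theory, its number of generators is bounded independently of $N$.

Write $\mathcal G(j)$ for the intersection of the open normal subgroups of index at most $j$ in a profinite group $\mathcal G$. The ultraproduct of the groups $\mathcal G_{Q,N}/\mathcal G_{Q,N}(j)$ is finite. Let $\mathcal G_Q$ be the inverse limit of these ultraproducts over $j$.

The group $\mathcal G_Q$ is topologically finitely generated. A continuous homomorphism from it to a finite group amounts to homomorphisms from $\mathcal G_{Q,N}$ for almost all $N$. By a diagonal argument, $\prod_N\Gamma_{F^+}$ surjects onto $\mathcal G_Q$. Let $\mathcal G_Q'$ be the index two subgroup corresponding to $F$.

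There are maps $\Gamma_v\to\mathcal G_Q$ for $v\in S$. Each $q\in Q$ gives commuting elements $\phi_q,\tau_q\in\mathcal G'_Q$. They are the limits of Frobenius lifts and of generators of $p$-primary tame inertia, the latter normalised by a fixed generator of $\mathbb Z_p(1)$.

Call $\gamma\in\mathcal G'_Q$ *regular* if $\chi_p(\gamma)=1$ and $\rho(\gamma)$ has distinct eigenvalues. The regular elements of the commutator subgroup of $\mathcal G'_Q$ have Zariski dense image in the monodromy group, so their images span $\mathfrak d$. By Chebotarev's theorem at each $N$, any regular $\gamma$ is the image of $\phi_q$ for a new ultraprime $q$.

**From now on every $\phi_q$ is regular.** Order the eigenvalues $\alpha_{q,1},\dots,\alpha_{q,n}$ of $\rho(\phi_q)$, and let $e_{q,k}\in\mathfrak d$ be the eigenprojectors.

### Selmer groups

Let $H^1_Q(M)\subset H^1(\mathcal G_Q,M)$ consist of the classes lying in $H^1_f$ at $S$. Let $H^1_f(M)$ consist of those that are also unramified at $Q$. Lower-case $h$ denotes dimension.

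**Lemma 4.1.** *Let $M$ be a continuous $E$-representation of $\mathcal G_Q$, de Rham at $p$. At each $q\in Q$, suppose that $M$ is the sum of an unramified representation and one on which $\tau_q-1$ is invertible. Then*
$$h^1_f(M)-h^1_f(M^*(1))=h^0(M)-h^0(M^*(1))+\sum_{v|p}\dim D_{\rm dR}/\mathrm{Fil}^0-\sum_{v|\infty}h^0(\Gamma_v,M).$$
*For $x\in H^1_Q(M)$ and $z\in H^1_f(M^*(1))$,*
$$\sum_{q\in Q}\langle x(\tau_q),z(\phi_q)\rangle=0,\tag{4.1}$$
*where each term is computed in the unramified summand.*

*Proof.* Choose a lattice and reduce it modulo $p^j$. For almost all $N$ this is a Galois module, to which the Greenberg–Wiles formula and global reciprocity apply. The ramified summands at $Q_N$ have cohomology of bounded order.

Cocycles satisfying the local conditions are determined by their values on finitely many generators. Up to bounded error, they are cut out by $\mathcal O$-linear equations independent of $j$. Thus every group in the formula has order $|\mathcal O/p^j|^h$ up to a bounded factor, where $h$ is the corresponding dimension over $E$. Let $j\to\infty$. The terms of (4.1) are, up to a common sign, the limits of the local Tate pairings. ∎

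### Pseudocharacters

Let $R_N$ be the universal deformation ring of the determinant of $\bar\rho$ on $\mathcal G'_{Q,N}$, in the sense of Chenevier [Ch]. For almost all $N$, it is a quotient of one Noetherian ring, namely the corresponding ring for a finitely generated free profinite group.

Consequently, determinants lifting $\bar\rho$ with values in a fixed finite ring factor through groups of bounded order. A sequence of them defines a continuous determinant of $\mathcal G'_Q$. Identities valid for almost all $N$ hold in the limit.

For $v|p$, all $r_x$ of level $U$ at $p$ become semistable over one finite extension of $F_v$, with weights in one interval. Let $\mathfrak a_v\subset\mathcal O[[\Gamma_v]]$ be the common annihilator of all representations with this property.

By Liu's theorem on limits of torsion semistable representations [Li], **a continuous $E$-representation killed by $\mathfrak a_v$ is de Rham**. Indeed, each finite quotient of a lattice in it is a subquotient of one of the representations defining $\mathfrak a_v$.

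The trace $T$ of each such $r_x$ satisfies
$$T(c\gamma c)=T(\gamma^{-1}),\qquad T(a\gamma)=0\quad(a\in\mathfrak a_v).\tag{4.2}$$

## 5. A family of representations

Put $\Lambda=E[[s_{q,k}:q\in Q,\ 1\le k\le n]]$.

**Proposition 5.1.** *There is a continuous lift $\tilde\rho_s:\mathcal G_Q\to\mathrm{GL}_n(\Lambda)\rtimes\mathrm{Gal}(F/F^+)$ of $\tilde\rho$, de Rham at $p$ modulo every power of $(s)$, with the following property. The element $\tau_q$ acts by $1+s_{q,k}$ on the eigenline of $\phi_q$ lifting the $\alpha_{q,k}$-eigenline.*

We write $\rho_s$ for the restriction to $\mathcal G'_Q$. The proof also identifies its trace with a family of Hecke eigenvalues on $G_0$, in (5.1) below.

### Step 1. Limits of complexes

Let $\Delta_N$ be the maximal $p$-power quotient of $\prod_q(k(q_N)^\times)^n$, with generators determined by the inertia generators. Let $(C_N)$ be complexes of finite free $\mathcal O[\Delta_N]$-modules in a fixed range of degrees. Their ranks need not be bounded.

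Put $A=\mathcal O[s]/(s)^D$. Sending the generators to the $1+s_{q,k}$ gives maps $\mathcal O[\Delta_N]\to A/p^{j_N}$ with $j_N\to\infty$.

Consider the additive category whose objects are sequences of finite free $A$-modules. Its morphisms are sequences of maps, modulo those tending $p$-adically to zero, with $p$ inverted. Endomorphisms have a trace in $A[1/p]$, the limit of the traces.

Lifting the differentials of $C_N\otimes A/p^{j_N}$ gives a complex $C^{(D)}$ in this category. Let $\mathbf H(C^{(D)})$ be the cohomology of $\mathrm{Hom}(A,C^{(D)})$. The latter is a complex of Banach spaces, flat over $A[1/p]$ and compatible with change of $D$.

**Lemma 5.2.** *Let $t$ be a sequence of endomorphisms of the $C_N$, divided by a fixed power of $p$. Suppose it acts on $\mathbf H(C^{(1)})$ as an idempotent, whose image has finite dimension $l$ and lies in one even degree $d$. Then there is a polynomial $e=e_D(t)$, lifting this idempotent, and there are maps*
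$$A^l[-d]\xrightarrow{\,i\,}C^{(D)}\xrightarrow{\,j\,}A^l[-d]$$
*with $ji=1$ and $ij$ homotopic to $e$. In particular, for any endomorphism $f$ of $C^{(D)}$, the alternating trace of $fe$ is $\operatorname{tr}(jfi)$.*

*Proof.* We first show that an endomorphism $f$ of a bounded complex $C$ which vanishes on $\mathbf H$ is nilpotent up to homotopy.

Let $x:P\to C^a$ be a morphism with $\partial x=0$. For each $v\in\mathrm{Hom}(A,P)$, the element $fxv$ is a boundary. By the open mapping theorem, it has a primitive of uniformly bounded norm for $v$ in the unit ball. For each $N$ and each basis vector of $P_N$, choose a best approximate primitive within this bound. The errors tend to zero uniformly, as one sees by taking for $v$ the sequence of worst basis vectors. Thus $fx=\partial w$ for a morphism $w$.

It follows that composing with $f$ turns a chain map vanishing in degrees greater than $a$ into one homotopic to a map vanishing in degrees at least $a$. This proves the nilpotence.

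By dévissage, $(t^2-t)^D$ kills $\mathbf H(C^{(D)})$. So $t^2-t$ is nilpotent up to homotopy, and a polynomial $e$ in $t$ is an idempotent lift. The polynomial depends only on $D$ and the range of degrees.

For any finite $A[1/p]$-module of coefficients, the $e$-part of the cohomology lies in degree $d$, again by dévissage. It is therefore an exact functor of the coefficients. Hence $e\mathbf H^d(C^{(D)})$ is free of rank $l$, and a basis gives $i$.

The pair $(1,e)$ induces an endomorphism of the cone of $i$ that vanishes on cohomology, so is nilpotent up to homotopy. Hence $e$ factors as $ij$. Since $i$ is injective on cohomology, $ji=1$. ∎

### Step 2. The projector

Let $U_0(Q_N)\subset U$ have Iwahori level at $Q_N$, and let $U_1(Q_N)$ be the kernel of its map to $\Delta_N$. Apply Step 1 to integral structures of level $U_1(Q_N)$ on
$$R\Gamma(X_{\bar F},\mathcal L),\qquad\mathcal A(G_0),\qquad\mathcal A_H.$$
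These are perfect over $\mathcal O[\Delta_N]$, because $U$ is small. Call the first two $C_N$ and $M_N$. Hecke operators and Galois elements act on $C_N$ up to homotopy.

At $q_N$, the double cosets of dominant diagonal elements commute and are invertible. They give operators $U_{q,k}(\gamma)$, for $\gamma$ in the local Weil group, with $U_{q,k}(\tau_q)$ the $k$th diamond operator. By (U1) and the theory of Jacquet modules, they can be normalised so that their eigenvalues on $x$ are the eigenvalues of $r_x(\gamma)$. The normalising factors are powers of the norm of $q_N$, and tend to $1$.

Let $P$ be $\mathbf H$ for $D=1$, in any of the three cases. This is the limit at level $U_0(Q_N)$. Since the norms tend to $1$, the Iwahori–Hecke algebras act through the group algebra $\mathcal R\rtimes W$, where
$$\mathcal R=E[X_{q,k}^{\pm1}],\qquad W=S_n^Q,\qquad X_{q,k}=U_{q,k}(\phi_q).$$
Pullback and trace identify $P^W$ with the space of level $U$. The algebra $\mathcal R^W$ acts on $t_0P^W$ by evaluation at $\alpha=(\alpha_{q,k})$.

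Let $\delta\in\mathcal R^W$ be the product of the discriminants, so that $\delta(\alpha)\neq0$. By Galois descent, the map $\mathcal R\otimes_{\mathcal R^W}P^W\to P$ becomes an isomorphism after inverting $\delta$. Moreover, some power $\delta^a$ lies in the two-sided ideal generated by $\sum_{w\in W}w$, and so kills the cokernel.

Choose $t_Q\in\delta^a\mathcal R$ equal to $1$ at $\alpha$ and to $0$ at its other $W$-translates. Then $t=t_0t_Q$ is an idempotent on $P$, with image isomorphic to $t_0P^W$. Lift it to level $U_1(Q_N)$ using the $U_{q,k}(\phi_q)$.

Apply Lemma 5.2 and let $D\to\infty$. We obtain:

* from $C_N$, a free $\Lambda$-module $\mathcal V$ of rank $n$, with an action of $\Gamma=\prod_N\Gamma_F$ and with $\mathcal V/(s)=V$;
* from $M_N$, a free $\Lambda$-module of rank one;
* from each $\mathcal A_H$, zero.

### Step 3. Traces

Let $\mathbb T_N\subset\mathrm{End}(M_N)$ be generated by the $U_{q,k}$ and the spherical operators at split places outside $S\cup Q_N$. The rank one module gives a homomorphism
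$$\lambda:\prod_N\mathbb T_N\to\Lambda,\qquad\lambda(b)\equiv\lim_N\operatorname{tr}(b_Ne_D(t_N))\pmod{(s)^D}.$$
It kills sequences of nilpotent elements, since these contribute trace zero. Modulo $(s)^D$ its image is bounded, so is a finite $\mathcal O$-algebra. Modulo any power of $p$ in that algebra, $\lambda$ is given by ring homomorphisms on $\mathbb T_N$ for almost all $N$.

The $r_x$ define a determinant of $\Gamma_F$ with values in the spherical subalgebra of $\mathbb T_N$, which is reduced. Composing with $\lambda$ gives, by §4, a continuous determinant of $\mathcal G'_Q$ over $\Lambda$. Its trace $T_\lambda$ satisfies (4.2).

Apply (3.3) to polynomials in $t_N$ multiplied by diamond operators. This shows that (3.3) holds for traces with values in $E[\Delta_N]$. Given $\gamma=(\gamma_N)\in\Gamma$, choose $\mathrm{Frob}_{w_N}$ to agree with $\gamma_N$ on the cohomology of $C_N\otimes A/p^j$ for $j\le j_N$, and in the determinant modulo $p^N$. Lemma 5.2 then gives
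$$\operatorname{tr}(\gamma\mid\mathcal V)=T_\lambda(\gamma).\tag{5.1}$$

### Step 4. Duality

Let $\theta$ be complex conjugation of matrices in an orthogonal basis of the Hermitian space of $G$, and put $x^\dagger=\theta(x)^{-1}$. The automorphism $\theta$ carries the Shimura datum to its conjugate, and carries $\xi$ to $\xi^\vee$. So the complex conjugate of $X_K$ is $X_{\theta K}$, compatibly with Hecke operators [MS].

Let $C_N^-$ be the complex of level $\theta U_1(Q_N)$. Poincaré duality identifies the conjugate dual of $C_N$ with $C_N^-[2n-2]$, up to a bounded isogeny. The transpose of the operator $[x]$ is $[x^\dagger]$. At $q_N$, the map $\dagger$ fixes diagonal matrices and replaces the Iwahori subgroup by its opposite. The identification is therefore $\Delta_N$-linear, and $t^\dagger$ cuts out $\mathcal V^{c\vee}$ from $(C_N^-)$.

We construct a correspondence from $C_N$ to $C_N^-$.

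At $q_N$, pull back to the intersection of the two levels and then take the trace. This commutes with $\Delta_N$. For $D=1$ it is, after conjugating the opposite Iwahori subgroup back, the longest element of $S_n$. So it is invertible, and it intertwines $X_{q,k}$ with $X_{q,k}^\dagger$.

Away from $Q_N$, we have $\pi_f^\vee\circ\theta\cong\pi_f$ [MVW, Chapitre 4]. Choose a fixed Hecke correspondence carrying the line $t_0\pi_f$ onto the line $t_0^\dagger\pi_f$.

Composing these with the projector gives a $\Gamma$-equivariant map $\mathcal V\to\mathcal V^{c\vee}$. It is an isomorphism modulo $(s)$, hence an isomorphism.

### Step 5. Conclusion

The constituents $\sigma_i$ of $V$ are distinct and conjugate self-dual. Since $V\cong V^{c\vee}$, every irreducible subrepresentation is also a quotient, and therefore splits off. Thus $V\cong\rho$.

Let $\mathcal B$ be the image of $\Lambda[\Gamma]$ in $\mathrm{End}(\mathcal V)$. Lift matrix units from $\prod\mathrm{End}(\sigma_i)$ to $\mathcal B$. This gives a decomposition $\mathcal V=\bigoplus\mathcal V_i$ of $\Lambda$-modules, with
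$$\mathcal B=\bigoplus_{i,j}\mathfrak b_{ij}\mathrm{Hom}(\mathcal V_j,\mathcal V_i)$$
for ideals $\mathfrak b_{ij}$, where $\mathfrak b_{ii}=\Lambda$.

Duality gives an anti-automorphism of $\mathcal B$ that fixes each block idempotent up to conjugacy. Hence $\mathfrak b_{ij}\ne0$ if and only if $\mathfrak b_{ji}\ne0$. So $\mathcal B\otimes\mathrm{Frac}\,\Lambda$ is a product of matrix algebras, and the trace pairing embeds $\mathcal B$ in a finite free $\Lambda$-module.

By (5.1) and (4.2), the action therefore factors through a continuous representation $\rho_s$ of $\mathcal G'_Q$ killed by every $\mathfrak a_v$. This gives the de Rham property.

Put $\alpha_{q,k}(s)=\lambda(U_{q,k}(\phi_q))$. The eigenvalues of $\rho_s(\phi_q)$ are the $\alpha_{q,k}(s)$, and those of $\rho_s(\phi_q\tau_q)$ are the $\alpha_{q,k}(s)(1+s_{q,k})$. The two matrices commute and the $\alpha_{q,k}$ are distinct. This gives the assertion about $\tau_q$.

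Finally, write $\rho_s(c\gamma c)=J\,{}^t\!\rho_s(\gamma)^{-1}J^{-1}$. By Schur's lemma, $J(0)$ is a block scalar multiple of the symmetric matrix $\rho(c)$. The transpose of $J$ satisfies the same equation, so we may replace $J$ by $(J+{}^tJ)/2$. A change of basis then gives $J=\rho(c)$, and we put $\tilde\rho_s(c)=\tilde\rho(c)$. This proves Proposition 5.1. ∎

## 6. The family is block diagonal

Let $\mathcal N$ be the common kernel of $\tilde\rho$ and $\chi_p$. The quotient by $\mathcal N$ is a $p$-adic Lie group with reductive Lie algebra. That algebra acts semisimply and without invariants on $\mathfrak o$, $\mathfrak o(1)$ and $\mathfrak d(1)$. So restriction to $\mathcal N$ is injective on $H^1$ of these modules.

**Lemma 6.1.** $H^1_f(\mathfrak d(1))=H^1_f(\mathfrak d)=0$.

*Proof.* Let $b\in H^1_f(\mathfrak d(1))$, and let $\gamma$ be regular. Choose $q$ with $\phi_q$ mapping to $\gamma$. By (3.2), the derivatives of $\tilde\rho_s$ give classes in $H^1_{\{q\}}(\mathfrak d)$ with values $e_{q,k}$ at $\tau_q$. By (4.1), $\operatorname{tr}(\rho(\gamma)b(\gamma))=0$.

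Replacing $\gamma$ by $h\gamma$ with $h\in\mathcal N$ gives $\operatorname{tr}(\rho(\gamma)b(h))=0$. The $\rho(\gamma)$ span $\mathfrak d$, so $b|_{\mathcal N}=0$, and hence $b=0$. The second vanishing follows from Lemma 4.1 and (3.1). ∎

### A reciprocity calculation

Let $\Sigma$ be a nonempty set of pairs $i<j$, and put $\mathfrak o_\Sigma=\bigoplus_\Sigma\mathfrak g_{ij}$. For a cocycle $y$ with class in $H^1_f(\mathfrak o_\Sigma)$, define a de Rham representation $\mathcal E_y=\mathfrak d\oplus\mathfrak o_\Sigma$ by
$$\gamma(X,Y)=(\gamma X,\ \gamma Y+[y(\gamma),\gamma X]).$$
By Lemma 4.1, (3.1) and $H^0(\mathfrak d)=0$,
$$h^1_f(\mathcal E_y^*(1))=h^1_f(\mathcal E_y)\ge h^1_f(\mathfrak o_\Sigma).\tag{6.1}$$

Using the trace form, write a cocycle in $\mathcal E_y^*(1)$ as $(b,z)$. Then $z$ is a cocycle in $\mathfrak o_\Sigma(1)$, and on $\ker\chi_p$ we have
$$b(\gamma\gamma')=b(\gamma)+\gamma b(\gamma')+[y(\gamma),\gamma z(\gamma')]_{\mathfrak d}.$$
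For regular $\gamma$, each $X\in\mathfrak d^\gamma$ has a unique $\gamma$-invariant lift to $\mathcal E_y$. Its pairing with $(b,z)(\gamma)$ depends only on the cohomology class, and equals
$$\Phi(\gamma,X)=\operatorname{tr}(Xb(\gamma))+\operatorname{tr}\bigl([(1-\gamma)^{-1}y(\gamma),X]\,z(\gamma)\bigr).$$

For $h\in\mathcal N$, we have $y(h^k\gamma)=ky(h)+y(\gamma)$, and likewise for $z$. Also
$$b(h^k\gamma)=b(\gamma)+kb(h)+k[y(h),z(\gamma)]_{\mathfrak d}+\tbinom k2[y(h),z(h)]_{\mathfrak d}.$$
Taking second differences in $k$ gives
$$\Phi(\gamma,X)-2\Phi(h\gamma,X)+\Phi(h^2\gamma,X)=\operatorname{tr}\Bigl(\Bigl[\frac{1+\gamma}{1-\gamma}\,y(h),X\Bigr]z(h)\Bigr).\tag{6.2}$$

Let $\mathcal Y$ and $\mathcal Z$ be the spans of $y(\mathcal N)$ and $z(\mathcal N)$. They are subrepresentations with no common constituent. Hence the additive group $\{(y(h),z(h)):h\in\mathcal N\}$ spans $\mathcal Y\oplus\mathcal Z$, and is Zariski dense in it. This proves:

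**(6.3)** *A bilinear form that vanishes at $(y(h),z(h))$ for all $h\in\mathcal N$ vanishes on $\mathcal Y\times\mathcal Z$.*

Choose spaces of cocycles $Y_{ij}$ on $\mathcal G_\emptyset$ mapping isomorphically onto $H^1_f(\mathfrak g_{ij})$. Put $Y_\Sigma=\bigoplus_\Sigma Y_{ij}$, and let $Y_\Sigma^\circ$ be the open subset where every component is nonzero.

**Lemma 6.2.** *There is a finite set $Q_0$ with the following property, even after enlarging $E$. For every $\Sigma$, every $y\in Y_\Sigma^\circ$ and every nonzero class in $H^1_f(\mathcal E_y^*(1))$, some $\Phi(\phi_q,e_{q,k})$ with $q\in Q_0$ is nonzero.*

*Proof.* For $X=\rho(\gamma)$, the right side of (6.2) is
$$\operatorname{tr}\bigl(\rho(\gamma)(y(h)z(h)+z(h)y(h))\bigr).$$
As $(\gamma,h)$ varies, these are bilinear forms on fixed finite-dimensional spaces of cocycles. Finitely many of them span the rest. Put into $Q_0$ ultraprimes with Frobenius elements $\gamma,h\gamma,h^2\gamma$ for these finitely many pairs.

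By the proof of Lemma 6.1, finitely many of the functionals $b\mapsto\operatorname{tr}(\rho(\gamma)b(\gamma))$ separate $H^1(\mathcal G_\emptyset,\mathfrak d(1))$. Add ultraprimes for these $\gamma$ too.

Suppose all $\Phi(\phi_q,e_{q,k})$ vanish. By (6.3),
$$(YZ+ZY)_{\mathfrak d}=0\qquad\text{for all }Y\in\mathcal Y,\ Z\in\mathcal Z.$$
Different $\mathfrak g_{ij}$ have no common constituent, so $\mathcal Y$ and $\mathcal Z$ are the sums of their components $\mathcal Y_{ij}$ and $\mathcal Z_{ij}$.

Fix a pair in $\Sigma$, labelled so that $n_i\ge2$. The space $\mathcal Y_{ij}$ is nonzero and stable under $c$, so it projects onto both $\mathrm{Hom}(\sigma_j,\sigma_i)$ and $\mathrm{Hom}(\sigma_i,\sigma_j)$. If $\mathcal Z_{ij}\ne0$, the same holds for it. Denote these two projections by the superscripts $+$ and $-$. We have
$$Y^+Z^-+Z^+Y^-=0\quad\text{in }\mathrm{End}(\sigma_i).$$
The elements $Z$ with $\operatorname{rank}Z^+\le1$ span $\mathcal Z_{ij}$, so one of them has $Z^-\ne0$. Since $n_i\ge2$, we can choose $Y$ so that the image of $Y^+Z^-$ is not contained in that of $Z^+$. This is a contradiction.

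Thus $\mathcal Z=0$, so $z$ is a coboundary and we may take $z=0$. Then $b$ is a cocycle in $\mathfrak d(1)$, and the remaining ultraprimes show that its class vanishes. ∎

**Proposition 6.3.** *If $Q\supset Q_0$, then $\tilde\rho_s$ is conjugate to a block diagonal lift.*

*Proof.* Write $\tilde\rho_s=\exp(X_s)\tilde\rho$. Suppose the $\mathfrak o$-component of $X_s$ vanishes modulo $(s)^d$, where $d\ge1$, and let $y(s)$ be its term of degree $d$. It suffices to remove this term by conjugating by a matrix congruent to $1$ modulo $(s)^d$.

Let $\mathbf S=\{\pm1\}^m$ be the group of block scalar signs. It centralises $\tilde\rho$, and acts on $\mathfrak g_{ij}$ through $\nu\mapsto\nu_i\nu_j$.

*Comparing two lines.* Suppose that $y(a)=\nu y(a')=y_0$, where $a,a'\in E^{n|Q|}$ and $\nu\in\mathbf S$. Restrict the family to the lines $s=xa$ and $s=xa'$, and conjugate the second by $\nu$. The diagonal and off-diagonal parts of $X_s$ on the first line have the form
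$$xD+O(x^2),\qquad x^dy_0+x^{d+1}Z+O(x^{d+2}).$$
On the second line they have the same form, with $D',Z'$ in place of $D,Z$. We claim that
$$\exp\bigl(\varepsilon_1y_0+\varepsilon_2(D-D')+\varepsilon_1\varepsilon_2(Z-Z')\bigr)\tilde\rho\tag{6.4}$$
is a de Rham homomorphism over $E[\varepsilon_1,\varepsilon_2]/(\varepsilon_1^2,\varepsilon_2^2)$.

Each homomorphism identity is given by an $\mathbf S$-stable ideal of power series in finitely many values of $X$. So is the de Rham condition, because $\Gamma_v$ is topologically finitely generated and de Rham representations are closed under sums and subquotients. It suffices to test $\mathbf S$-eigenvectors $f$ in these ideals.

If $f$ is invariant, it has no monomial of degree exactly one in the off-diagonal variables. Its value at (6.4) is then $\varepsilon_2\,df(D-D')$, which is zero.

Otherwise every monomial of $f$ contains an off-diagonal variable. Write its terms of degree at most two as $f_1(Y)+f_2(D,Y)+f_3(Y)$, with $f_1$ linear, $f_2$ bilinear and $f_3$ quadratic. The coefficients of $x^d$ and $x^{d+1}$ on the first line give
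$$f_1(y_0)=0,\qquad f_1(Z)+f_2(D,y_0)+\mathbf 1_{d=1}f_3(y_0)=0.$$
Subtracting the same equation for the second line shows that $f$ vanishes at (6.4). This proves the claim.

Taking $a=a'$ and $\nu=1$ shows that each $y(a)$ is a de Rham cocycle. It is unramified at $Q$, since $\phi_q$ commutes with $\tau_q$ and has no invariants on $\mathfrak o$. After conjugation, we may therefore assume that $y$ is a polynomial map into $\bigoplus Y_{ij}$. Suppose it is nonzero, and let $\Sigma$ index its nonzero components.

View (6.4) as a deformation of $(1+\varepsilon_1y_0)\tilde\rho$. Its cocycle takes values in the subrepresentation $\mathfrak d\oplus\varepsilon_1\mathfrak o$, and by (3.2) projects to a class in $H^1_Q(\mathcal E_{y_0})$. The value at $\tau_q$ is fixed by $\phi_q$, and has diagonal component $\sum_k(a-a')_{q,k}e_{q,k}$. By (4.1),
$$a-a'\in K(y_0),\tag{6.5}$$
where
$$K(y_0)=\Bigl\{v:\ \sum_{q,k}v_{q,k}\Phi(\phi_q,e_{q,k})=0\ \text{ for all classes in }H^1_f(\mathcal E_{y_0}^*(1))\Bigr\}.$$
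For $y_0\in Y_\Sigma^\circ$, Lemma 6.2 and (6.1) give $\dim K(y_0)\le n|Q|-\dim Y_\Sigma$.

*Counting dimensions.* Work over $\overline{\mathbb Q}_p$. By (6.5) with $\nu=1$, the fibre of $y$ over $y_0\in Y_\Sigma^\circ$ lies in a coset of $K(y_0)$. Hence $y$ is dominant onto $Y_\Sigma$. Every nonempty fibre has dimension at least $n|Q|-\dim Y_\Sigma$, so each nonempty fibre over $Y_\Sigma^\circ$ is the whole coset.

Choose $\nu$ acting nontrivially on $Y_\Sigma$. By dominance, there are $a,a'$ with $y(a)=\nu y(a')\in Y_\Sigma^\circ$. By (6.5), $a'$ lies in the same fibre as $a$. So $y(a)=\nu y(a)$, which is impossible in $Y_\Sigma^\circ$. Therefore $y=0$. ∎

## 7. Killing Selmer groups by twisting

Let $\mathcal X_Q$ be the finite free $\mathbb Z_p$-module of continuous homomorphisms $\Psi:\mathcal G'_Q\to\mathbb Z_p$ that vanish on the decomposition groups at $S$ and satisfy $\Psi(c\gamma c)=-\Psi(\gamma)$. Put
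$$\rho_\Psi=\bigoplus_{i=1}^m\sigma_i\otimes(1+2p)^{i\Psi}.$$
This extends to $\mathcal G_Q$ by sending $c$ to $\tilde\rho(c)$. Its adjoint representation is $\mathfrak d\oplus\bigoplus\mathfrak g_{ij}^\Psi$.

Call $\Psi$ *regular* if every $\rho_\Psi(\phi_q)$ with $q\in Q$ has distinct eigenvalues. In that case $\mathfrak g_{ij}^\Psi$ has no local cohomology at $Q$.

**Lemma 7.1.** *Let $\gamma$ be regular and $h\in\mathcal N$. Form $Q'$ by adjoining ultraprimes $q_0,q_1,q_2$ with Frobenius elements $\gamma,h\gamma,h^2\gamma$. There is $\Psi'\in\mathcal X_{Q'}$, unramified at $Q$, whose values on the $\tau_{q_k}$ are a nonzero multiple of $(1,-2,1)$.*

*Proof.* The Kummer cocycle of an $S$-unit of $F$ is a homomorphism on $\ker\chi_p$. Its second difference at $\gamma,h\gamma,h^2\gamma$ is therefore zero. So for each $j$ and almost all $N$, the combination $(1,-2,1)$ of the $p^j$th power residue symbols at the three primes kills the $S$-units.

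This combination defines a character of the image of $\prod_{v\in S\cup\infty}F_v^\times\times\prod_{v\notin S}\mathcal O_v^\times$ in the idèle class group. Precompose it with the power map whose exponent is the class number, and pass to the limit. Subtracting the conjugate by $c$ gives $\Psi'$. ∎

**Proposition 7.2.** *There are $Q\supset Q_0$ and a nonzero regular $\Psi\in\mathcal X_Q$ with $H^1_Q(\mathfrak g_{ij}^\Psi)=0$ for all $i<j$.*

*Proof.* Fix $i<j$. The local conditions at $S$ do not depend on $\Psi$. So the Selmer cocycles are the solutions of a linear system whose coefficients are analytic in $\Psi$, and the coboundaries have constant dimension.

Thus $h^1_Q(\mathfrak g_{ij}^\Psi)$ attains its minimum outside a proper analytic subset of $\mathcal X_Q$. This minimum does not increase with $Q$, since a general $\Psi\in\mathcal X_Q$ is regular for any given larger set. It therefore suffices to show that the minimum over all $(Q,\Psi)$ is zero for each pair separately.

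Take a minimising pair with $\Psi$ regular and nonzero, which is possible by Lemma 7.1. Suppose $y\in H^1_Q(\mathfrak g_{ij}^\Psi)$ is nonzero. Define $\mathcal E=E1_i\oplus\mathfrak g_{ij}^\Psi$ by the same formula as $\mathcal E_y$, and shrink $\mathcal N$ so that it kills $\Psi$. Statements (6.1), (6.2) and (6.3) hold for $\mathcal E$, with the same proofs. In particular, there is a nonzero class $(b,z)\in H^1_f(\mathcal E^*(1))$.

We check that the class of $z$ is nonzero. The local maps $H^1_f(\mathcal E)\to H^1_f(E1_i)$ are surjective. At $Q$ this holds because $\mathcal E$ splits. At $S$ it follows from (3.2) and the additivity of $h^1_f-h^0$. So if $z$ were trivial, local duality would show that $(b,z)$ comes from
$$H^1_f((E1_i)(1))=(\mathcal O_F^\times\otimes E)^{c=-1}=0.$$

Since $\Psi\ne0$, the two summands of $\mathfrak g_{ij}^\Psi$ over $\mathcal G'_Q$ have different determinants. Hence $\mathfrak g_{ij}^\Psi$ is irreducible over $\mathcal G_Q$, and $\mathcal Y$ and $\mathcal Z$ are the whole spaces.

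Choose a regular $\gamma$ in the commutator subgroup of $\mathcal G'_Q$. The operator $1+\gamma$ is nonzero on $\mathfrak g_{ij}^\Psi$, because $\max(n_i,n_j)\ge2$. The operator $\operatorname{ad}1_i$ is invertible there. By (6.3), there is $h\in\mathcal N$ for which (6.2) is nonzero with $X=1_i$.

Apply Lemma 7.1 to $\gamma$ and $h$. The character $\Psi$ is still regular for $Q'$, so its Selmer dimension is unchanged and still minimal. The solutions of the linear system therefore form a vector bundle near $\Psi$ in $\mathcal X_{Q'}$. In particular, $y$ extends to first order in the direction $\Psi'$.

This says that the cup product of $\Psi'1_i$ with $y$ is the coboundary of a cochain whose restrictions at $S$ lie in $H^1_f$. Since $\Psi'$ vanishes at $S$, it follows that $\Psi'1_i$ lifts to $H^1_{Q'}(\mathcal E)$. Pair this lift with $(b,z)$. By (4.1), the left side of (6.2) is zero, a contradiction. ∎

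## 8. Proof of Theorem C

Fix $Q$ and $\Psi$ as in Proposition 7.2, and put
$$\rho^{(u)}=\bigoplus_i\sigma_i\otimes(1+u)^{i\Psi}:\mathcal G'_Q\to\mathrm{GL}_n(\mathcal O[[u]]).$$

### Step 1. The twists lie in the formal family

Specialise $\rho_s$ by $1+s_{q,k}\mapsto(1+u)^{i\Psi(\tau_q)}$, where $e_{q,k}$ belongs to the $i$th block. By Proposition 6.3, the result is block diagonal. It agrees with $\rho^{(u)}$ on every $\tau_q$.

If the two lifts, extended to $\mathcal G_Q$, agree modulo $u^k$, their difference modulo $u^{k+1}$ is a class in $H^1_f(\mathfrak d)$. This group vanishes by Lemma 6.1. So the lifts are conjugate, and the specialisation of $T_\lambda$ is $\operatorname{tr}\rho^{(u)}$.

### Step 2. The twisting line is generically isolated

Choose $k_N\to\infty$ slowly, and characters $\Psi_N:\Gamma_F\to\mathbb Z/p^{k_N}$ with limit $\Psi$. We take them anti-invariant under $c$, trivial at $S$, and unramified outside $Q_N$ and its conjugates. We also take their values on the inertia generators to be the reductions of the $\Psi(\tau_q)$. Put
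$$B_N=\mathcal O[u]/((1+u)^{p^{k_N}}-1).$$
The representation $\bigoplus\sigma_i\otimes(1+u)^{i\Psi_N}$ defines a surjection $x_N:R_N[[u]]\to B_N$.

Let $M_N'$ be the $\bar\rho$-part of $M_N\otimes_{\mathcal O[\Delta_N]}B_N$, for the specialisation of Step 1. Let $R_N^+$ be the image of $R_N[[u]]$ in $\mathrm{End}(M'_N)\times B_N$, and put $\mathfrak q_N=\ker(R_N^+\to B_N)$.

The ring $R_N^+$ is reduced and $\mathcal O$-flat, so identities in it can be checked on points. Its pseudocharacter satisfies (4.2). By local–global compatibility, it also satisfies
$$T(P_q(\tau_q)\phi_q^k)=0\qquad(k\ge0).\tag{8.1}$$
Here $P_q(X)=X-1$ if $\Psi(\tau_q)=0$, and $P_q(X)=\prod_i(X-(1+u)^{i\Psi(\tau_q)})$ otherwise.

Let $R^+$ be the inverse limit over $j$ of the ultraproducts of the rings $R_N^+/\mathfrak m^j$. By §4, it is Noetherian and carries a pseudocharacter of $\mathcal G'_Q$ satisfying (4.2) and (8.1). Let $\mathfrak q$ be the kernel of its map to $\mathcal O[[u]]$.

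**Claim.** *The $\mathcal O[[u]]$-module $\mathfrak q/\mathfrak q^2$ is torsion.*

It suffices to show that its fibre over $E$ at $u=2p$ vanishes. A linear functional on this fibre gives a pseudocharacter $T$ over $E[\varepsilon]$ that deforms $\operatorname{tr}\rho_\Psi$ and satisfies (4.2) and (8.1). We must show that $T$ is constant.

The algebra $E[\varepsilon][\mathcal G'_Q]/\ker T$ is a finite-dimensional generalised matrix algebra [BC, Theorem 1.4.4]. Its modules are continuous and killed by the $\mathfrak a_v$, so they are de Rham. By (3.2), Shapiro's lemma and Proposition 7.2, it has no extensions between distinct simple modules. It is therefore $\prod M_{n_i}(E[\varepsilon])$.

Thus $T$ is the trace of a block diagonal de Rham deformation. By (4.2), its class is fixed by $c$, and gives $x\in H^1_Q(\mathfrak d)$.

The matrix $x(\tau_q)$ commutes with $\rho_\Psi(\phi_q)$, which has distinct eigenvalues. The polynomial $P_q$ has simple roots at $u=2p$. So (8.1) forces $x(\tau_q)=0$. By Lemma 6.1, $x=0$. This proves the claim.

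### Step 3. Actual twists are automorphic

Choose a nonzero $\Theta(u)$ in the Fitting ideal of $\mathfrak q/\mathfrak q^2$. Modulo any fixed power of $(p,u)$, this module agrees with $\mathfrak q_N/\mathfrak q_N^2$ for almost all $N$.

The Fitting ideal of the $R_N^+$-module $\mathfrak q_N$ annihilates $\mathfrak q_N$, and maps onto the Fitting ideal of $\mathfrak q_N/\mathfrak q_N^2$. We can therefore choose $f_N\in R_N^+$ with
$$f_N\mathfrak q_N=0,\qquad\lim_Nx_N(f_N)=\Theta.$$

Take $D$ with $\Theta\not\equiv0\pmod{u^D}$, and set
$$\Xi(u)=\lim_N\operatorname{tr}_{B_N}\bigl(f_Ne_D(t_N)\mid M'_N\bigr)\in\mathcal O[[u]][1/p].$$
Modulo $u^D$, this is the specialisation of $\lambda(f)$. By Step 1, that specialisation of $\lambda$ classifies the same determinant as $x_N$, to any fixed precision and for almost all $N$. Hence $\Xi\equiv\Theta\pmod{u^D}$. In particular $\Xi\ne0$, so it has finitely many zeros in the open unit disc.

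Let $\zeta$ be a $p$-power root of unity with $\Xi(\zeta-1)\ne0$. For almost all $N$, the operator $f_N$ is nonzero on the specialisation of $M'_N$ at $u=\zeta-1$. Its image is killed by $\mathfrak q_N$, so it is a Hecke eigenspace in characteristic zero with Galois representation
$$\bigoplus_i\sigma_i\otimes\zeta^{i\Psi_N}.$$
By (U1), this representation is attached to an isobaric automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$.

### Step 4. The contradiction

Choose $\zeta$ of large order, so that $\Xi(\zeta^k-1)\ne0$ for $1\le k\le m$. Choose one $N$ that works for all these roots of unity, and put $\psi=\zeta^{\Psi_N}$. Since $\Psi\ne0$, we can arrange that $\psi$ has order greater than $mn_1n_2$.

The representations
$$\rho_k=\bigoplus_i\sigma_i\otimes\psi^{ik}\qquad(0\le k\le m)$$
are attached to isobaric representations $\Pi_k$, and $\Pi_0=\pi_F$ is cuspidal. In the Grothendieck group of representations of $\Gamma_F$,
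$$\sum_{J\subset\{1,\dots,m\}}(-1)^{|J|}\,\rho_{m-|J|}\otimes\psi^{\sum_{j\in J}j}=\sum_i\sigma_i\otimes\prod_{j=1}^m(\psi^i-\psi^j)=0.$$
By Jacquet–Shalika [JS], the same relation holds among the cuspidal constituents of the corresponding twists of the $\Pi_k$.

The term with $J=\{1,\dots,m\}$ is a twist of $\pi_F$, and it must cancel. So $\Pi_k\cong\pi_F\otimes\psi^a$ for some $a$ and some $k\ge1$. Comparing Hodge–Tate weights gives $\sigma_i\otimes\psi^{ik}\cong\sigma_i\otimes\psi^a$ for each $i$. Taking determinants for $i=1,2$ gives $\psi^{kn_1n_2}=1$.

This contradicts the choice of $\psi$. Theorem C follows, and with it Theorems A and B. ∎
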